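# Arithmeticity of mapping class groups of high-dimensional manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the topological mapping class group of every closed simply connected manifold of dimension $d\ge5$ is residually finite, and hence virtually arithmetic. The same holds in the PL category, and in the smooth category when $d\not\equiv2 \pmod 4$. In the remaining smooth case we determine the finite residual. We also show that the theory breaks down for every nontrivial finite fundamental group: the finite residual can then be infinite. This disproves a published extension of Sullivan's arithmeticity theorem.

## 1. Introduction

Let CAT be Diff, PL or Top, and let $M$ be a compact connected oriented CAT manifold of dimension $d$. Write $\Gamma^{\rm CAT}(M)$ for the group of isotopy classes of orientation-preserving automorphisms that are the identity near $\partial M$. Put $W_g^{2k}=\#^g(S^k\times S^k)$.

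The *finite residual* ${\rm fr}(G)$ of a group is the intersection of its finite-index subgroups, and $G$ is *residually finite* if ${\rm fr}(G)=1$. A group is *virtually arithmetic* if it has an arithmetic subgroup of finite index. *Commensurability up to finite kernel* is the equivalence relation generated by passing to finite-index subgroups and to quotients by finite normal subgroups.

For $M$ closed and simply connected with $d\ge5$, Sullivan proved that $\Gamma^{\rm CAT}(M)$ is commensurable up to finite kernel with an arithmetic group ([Su2, Theorem 13.3]; see [Ku] and [Mez] for $d=5$ and the non-smooth case). Such a group is virtually arithmetic exactly when it is residually finite. Deciding arithmeticity therefore amounts to computing the finite residual.

### Previous results

* Krannich and Randal-Williams [KRW] showed, using a theorem of Deligne [De], that $\Gamma^{\rm Diff}(W_g^{2k})$ is not residually finite for $g\ge5$ and $k\equiv5 \pmod 8$.
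* Mezher [Mez] used embedding calculus to prove that $\Gamma^{\rm Top}(M)$ is residually finite when $M$ is **smoothable and 2-connected**, with $d\ge6$, or $d\ge5$ if $\partial M\ne\emptyset$. For closed smooth 2-connected $M$ he showed that ${\rm fr}(\Gamma^{\rm Diff}(M))$ lies in the image of the group $\Theta_{d+1}=\Gamma^{\rm Diff}(D^d)$ of homotopy spheres.
* Krannich, Kupers and Mezher [KKM] computed the finite residual of $\Gamma^{\rm Diff}(W_g^{2k})$ for odd $k\geq 3$.
* Triantafillou [Tr, Theorem 1] stated that Sullivan's theorem extends to the group of pseudoisotopy classes of diffeomorphisms of any closed orientable manifold with finite fundamental group and $d\ge5$. Bustamante, Krannich and Kupers [BKK] found a gap in her work and recovered its finiteness consequences by another argument.

### New results

For smooth $M$, let $Z_M\subset\Gamma^{\rm Diff}(M)$ be the image of the finite cyclic group $bP_{d+2}\subset\Theta_{d+1}$ of homotopy spheres that bound parallelisable manifolds.

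**Theorem A.** *Let $M$ be a compact simply connected CAT manifold of dimension $d\ge5$, with arbitrary boundary.*

1. *If CAT is Top or PL, then $\Gamma^{\rm CAT}(M)$ is residually finite.*
2. *If CAT is Diff, then ${\rm fr}(\Gamma^{\rm Diff}(M))\subset Z_M$.*

Now let $M$ be closed and smooth, with $d=2k$ and $k$ odd. Let $\zeta\in Z_M$ be the class of the Milnor sphere. Let ${\rm Mon}(M)$ be the image of $\Gamma^{\rm Diff}(M)$ in the symplectic group of $H_k(M;\mathbb R)$. Let $c\in H^2(B{\rm Sp}_{2g}(\mathbb R);\mathbb Z)$ be the first Chern class. For a group $\Lambda$ with a real symplectic representation, put
$$S(\Lambda)=\{4\langle c,\alpha\rangle:\alpha\in H_2(\Lambda;\mathbb Z)\}\subset\mathbb Z .$$
This is the group of signatures of local systems over closed surfaces whose monodromy factors through $\Lambda$.

**Theorem B.** *Let $M$ be a closed simply connected smooth manifold of dimension $d\ge5$.*

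1. *If $d\not\equiv2 \pmod 4$, then $\Gamma^{\rm Diff}(M)$ is residually finite.*
2. *If $d\equiv2 \pmod 4$, then*
$${\rm fr}(\Gamma^{\rm Diff}(M))=\bigcap_\Lambda\{\zeta^x: x\in\mathbb Z,\ 8x\in S(\Lambda)\},$$
*where $\Lambda$ runs over the finite-index subgroups of ${\rm Mon}(M)$.*

**Corollary.** *Let $M$ be closed and simply connected with $d\ge5$. Then $\Gamma^{\rm CAT}(M)$ is virtually arithmetic, except precisely when CAT is Diff, $d\equiv2 \pmod 4$, and the intersection in Theorem B is nontrivial. Outside this case it embeds in some ${\rm GL}_N(\mathbb Z)$ and is virtually torsion-free.*

Simple connectivity cannot be weakened to finiteness of the fundamental group.

**Theorem C.** *Let $M_0$ be a closed connected oriented smooth manifold of dimension $2k\ge6$, with $k$ odd and $\pi_1M_0$ finite and nontrivial. Let $M=M_0\#W_g^{2k}$ with $g\ge4$. In each of the three categories, the groups of isotopy classes and of pseudoisotopy classes of automorphisms of $M$ have infinite finite residual. None of them is commensurable up to finite kernel with an arithmetic group.*

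For example, $(\mathbb{RP}^3\times S^3)\#W_4^6$ is a counterexample to [Tr, Theorem 1].

### Method

We do not use embedding calculus. We approximate the stable normal bundle of $M$ by normal structures of which $M$ carries only finitely many. Bordism classes of mapping tori then give homomorphisms on finite-index subgroups of the mapping class group. Together these detect everything except one surgery obstruction, which we analyse separately.

Detecting mapping classes through bordism of mapping tori is an idea of Kreck [Kr1, Kr2]. The use of profinite homotopy theory for residual finiteness goes back to Sullivan and Serre, as explained in [Mez]. Tangential structures with finiteness conditions were used for a different detection problem by Reutter and Schommer-Pries [RS]. The use of Deligne's theorem follows [KRW].

## 2. Facts about groups

We write $\widehat G$ for the profinite completion of $G$.

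**(G1)** Homomorphisms carry finite residuals into finite residuals. A finite-index subgroup has the same finite residual as the whole group. If $F$ is finite and normal, then ${\rm fr}(G/F)={\rm fr}(G)F/F$, because a finite subgroup of a residually finite group meets some finite-index subgroup trivially.

Hence finiteness of ${\rm fr}(G)$ is invariant under commensurability up to finite kernel. For such groups, so is the commensurability class of $G/{\rm fr}(G)$. Arithmetic groups are residually finite, so the Corollary and the last sentence of Theorem C follow from the other assertions.

**(G2)** Every homomorphism from a finite-index subgroup of $G$ to a finitely generated abelian group kills ${\rm fr}(G)$. If $G$ is finitely generated, then ${\rm fr}(G)=\bigcap[G',G']$, where $G'$ runs over the finite-index subgroups.

**(G3)** Every subgroup of a polycyclic group is closed in the profinite topology (Mal'cev; see [Se]). Consequently profinite completion preserves injections and exact sequences of polycyclic groups.

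**(G4)** Inverse limits are exact on towers of profinite groups. In a tower of finite groups, the image of the limit in a given stage equals the image of every sufficiently late stage.

## 3. Finite approximations of the normal structure

In §§3–5, $M$ is as in Theorem A and $\Gamma=\Gamma^{\rm CAT}(M)$. Fibres and pullbacks are homotopy fibres and homotopy pullbacks.

A space is *π-finite* if it has finitely many components, and each component has finitely many nonzero homotopy groups, all finite. Call a map from a space $Y$ to a tower $(Y_n)$ of π-finite spaces an *approximation* if:

* $\pi_0Y\to\lim\pi_0Y_n$ is injective;
* for $i\ge1$ and every basepoint, $\pi_iY$ is polycyclic and $\widehat{\pi_iY}\to\lim\pi_iY_n$ is an isomorphism.

We use the following standard facts ([Su1, Theorems 3.1 and 3.2 and their proofs], [BK]; see also [Mez, §2]). Let $Y$ be simply connected with finitely generated homotopy groups. Its profinite completion is represented by a natural tower $(Y[n])$ of simply connected π-finite spaces with these properties:

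**(S1)** ${\rm colim}_nH^*(Y[n];\mathbb F_p)\cong H^*(Y;\mathbb F_p)$ for every prime $p$.

**(S2)** For every finite complex $K$, the map ${\rm Map}(K,Y)\to({\rm Map}(K,Y[n]))$ is an approximation.

One may take $Y[n]$ to be the product, over primes $p\le n$, of the $n$-truncations of the $n$-th stages of the Bousfield–Kan $\mathbb F_p$-towers.

**Lemma 3.1.** *Let $Y\to(Y_n)$ and $Y'\to(Y_n')$ be approximations, with compatible maps $Y\to Y'$ and $Y_n\to Y_n'$. Then the induced map $F\to(F_n)$ of fibres over any point of $Y'$ is an approximation.*

*Proof.* The long exact sequences show that $F_n$ is π-finite and that $\pi_iF$ is polycyclic. By (G3), (G4) and the five lemma, $\widehat{\pi_iF}\cong\lim\pi_iF_n$ for $i\ge1$.

Suppose $x,y\in F$ have the same image in every $\pi_0F_n$. They lie in the same component of $Y$, so $[y]=\gamma[x]$ for some $\gamma\in\pi_1Y'$. For each $n$, the image of $\gamma$ in $\pi_1Y_n'$ stabilises $[x]$, and so comes from $\pi_1(Y_n,x)$. By compactness, the image of $\gamma$ in $\widehat{\pi_1Y'}$ comes from $\widehat{\pi_1(Y,x)}$. By (G3), $\gamma$ itself comes from $\pi_1(Y,x)$. Thus $[y]=[x]$. ∎

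Let $B$ be $BSO$, $BSPL$ or $BSTop$, according to the category. It is simply connected with finitely generated homotopy groups. Let $\nu:M\to B$ classify the stable normal bundle. Define spaces under $M$ and over $B$ by
$$X_n=M[n]\times_{B[n]}B\quad(n<\infty),\qquad X_\infty=M.$$
For a space $X$ over $B$, an *$X$-structure* on a CAT manifold is a lift of its stable normal bundle to $X$. Let $\Omega_j(X)$ be the bordism group of closed $j$-manifolds with $X$-structure. By transversality it is the $j$-th homotopy group of the Thom spectrum. For this and the other foundations in the topological category, see [KS].

Let $\mathcal L_n$ be the space of $X_n$-structures on $M$ that agree on $\partial M$ with the canonical structure $M\to X_n$. The canonical structure is its basepoint.

**Proposition 3.2.**

1. *The map $\mathcal L_\infty\to(\mathcal L_n)$ is an approximation.*
2. *For every prime $p$, ${\rm colim}_nH^*(X_n;\mathbb F_p)\cong H^*(M;\mathbb F_p)$.*
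3. *The groups $\Omega_j(X_n)$ are finitely generated, and $\widehat{\Omega_j(M)}\cong\lim_n\widehat{\Omega_j(X_n)}$.*

*Proof.* (1) Both $M$ and $\partial M$ have the homotopy types of finite complexes. The space ${\rm Map}_\partial(M,Y)$ of maps with prescribed boundary values is a fibre of ${\rm Map}(M,Y)\to{\rm Map}(\partial M,Y)$. By (S2) and Lemma 3.1, it is approximated by the spaces ${\rm Map}_\partial(M,Y[n])$ when $Y=M$ or $Y=B$. Moreover,
$$\mathcal L_\infty={\rm fib}\big({\rm Map}_\partial(M,M)\to{\rm Map}_\partial(M,B)\big),$$
$$\mathcal L_n\simeq{\rm fib}\big({\rm Map}_\partial(M,M[n])\to{\rm Map}_\partial(M,B[n])\big).$$
Apply Lemma 3.1 again.

(2) Use $\mathbb F_p$-coefficients, and let $F_n$ be the fibre of $B\to B[n]$. It is connected. Take the colimit of the Serre spectral sequences of $F_n\to B\to B[n]$. Its edge map from the base is an isomorphism by (S1).

Suppose ${\rm colim}\,\widetilde H^*(F_n)$ had a nonzero class, and take one of least degree. It would either survive or transgress nontrivially, and both contradict the edge map being an isomorphism. So this colimit vanishes. The Serre spectral sequences of $F_n\to X_n\to M[n]$ now give
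$${\rm colim}\,H^*(X_n)={\rm colim}\,H^*(M[n])=H^*(M).$$

(3) Each $X_n$ is connected, with finite fundamental group and finitely generated homotopy groups. So its homology and bordism groups are finitely generated.

Let $C_n$ be the cofibre of the map of Thom spectra induced by $M\to X_n$. By (2) and the Thom isomorphism, $\lim_nH_j(C_n;A)=0$ for $A=\mathbb F_p$, and hence for every finite abelian group $A$. The Atiyah–Hirzebruch spectral sequence and (G4) give $\lim_n\pi_j(C_n/m)=0$ for all $m\ge1$, where $C_n/m$ is the cofibre of multiplication by $m$.

Since $\pi_j(C_n)/m$ embeds in $\pi_j(C_n/m)$, it follows that $\lim_n\widehat{\pi_jC_n}=0$. Complete the long exact sequences of the cofibrations and take the limit over $n$. ∎

## 4. Mapping tori and the proof of Theorem A

Let $\mathcal M_n$ classify oriented CAT $M$-bundles, trivialised near the boundary, with a lift of the stable vertical normal bundle to $X_n$ that is canonical on the boundary. It fibres over the classifying space of such bundles without lifts, with fibre $\mathcal L_n$. Put
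$$\Delta_n=\pi_1\mathcal M_n,\qquad J_n=\pi_1\mathcal L_n .$$
For $n\le\infty$ there are compatible exact sequences
$$J_n\longrightarrow\Delta_n\longrightarrow\Gamma\longrightarrow\pi_0\mathcal L_n. \tag{4.1}$$
The last map is the action of $\Gamma$ on the canonical structure.

For $f\in\Gamma$, let $T_f$ be the closed $(d+1)$-manifold obtained from the mapping torus of $f$ by attaching $\partial M\times D^2$. Give $S^1$ the stable framing that extends over $D^2$. A lift $\psi\in\Delta_n$ of $f$ then gives an $X_n$-structure on $T_f$. Taking its bordism class defines
$$t:\Delta_n\longrightarrow\Omega_{d+1}(X_n).$$
This is a homomorphism. The required bordism is the bundle over a pair of pants in $S^2=\partial D^3$, with $\partial M\times D^3$ attached. The maps $t$ are compatible as $n$ varies. We also write $t$ for the composite with $J_n\to\Delta_n$.

The surgery obstruction group $L=L_{d+2}(\mathbb Z)$ is zero for odd $d$. For $d\equiv2 \pmod 4$ it is $\mathbb Z$, detected by one eighth of the signature. For $d\equiv0 \pmod 4$ it is $\mathbb Z/2$, detected by the Arf invariant. Each $x\in L$ is the obstruction of a normal map $P_x\to D^{d+2}$, where $P_x$ is framed and $\partial P_x$ is a homotopy sphere [Wa].

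In the smooth category, $x\mapsto\partial P_x$ defines a homomorphism $\omega:L\to\Gamma$ onto the central subgroup $Z_M$. We choose orientation conventions so that
$$T_{f\omega(x)}\cong T_f\#\partial P_x. \tag{4.2}$$
In PL and Top, $\partial P_x$ is the standard sphere. There we let $\omega$ be trivial, and (4.2) still holds.

Let $\psi\in\Delta_\infty$ lift $f$. The $M$-structure on the mapping torus restricts to the identity on a fibre. Together with the projection to $S^1$, it gives a fibre homotopy equivalence from the mapping torus to $M\times S^1$ that is the identity on the boundary. This extends to a homotopy equivalence
$$h:T_f\longrightarrow\partial(M\times D^2).$$
Suppose $t(\psi)=0$, and let $W$ be a nullbordism with $M$-structure. Since $D^2$ is contractible, $h$ extends to a degree-one normal map $W\to M\times D^2$. Let $\sigma(W)\in L$ be its surgery obstruction.

**Lemma 4.1.** *In this situation, $f=\omega(\sigma(W))$. Conversely, every element of $\omega(L)$ has a lift $\psi\in\Delta_\infty$ with $t(\psi)=0$.*

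*Proof.* Put $x=-\sigma(W)$ and $f'=f\omega(x)$. The boundary connected sum $W\natural P_x$ has boundary $T_{f'}$ and vanishing surgery obstruction. Surgery in its interior gives a manifold $W'\simeq M\times D^2$ with boundary $T_{f'}$. The inclusion of a fibre $M\to W'$ is a homotopy equivalence.

The manifold $T_{f'}$ is the union of two copies of $M\times I$. They are glued by the automorphism of $\partial(M\times I)$ that is $f'$ on $M\times\{1\}$ and the identity elsewhere. Thus $W'$ is a simply connected h-cobordism between these copies, relative to their boundary. By the h-cobordism theorem, the gluing map extends over $M\times I$. So $f'$ is pseudoisotopic to the identity.

Pseudoisotopy implies isotopy for compact simply connected manifolds of dimension at least 5, in all three categories ([Ce, Ro, BLR]; see also [Ku, Theorem 4.1]). Hence $f'=1$.

For the converse, give $(M\times D^2)\natural P_x$ the $M$-structure determined by the projection to $M$ and the framing of $P_x$. Its boundary is $T_{\omega(x)}$, with a structure that is the product structure outside a small disc. This defines the required lift. ∎

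*Proof of Theorem A.* Let $f\in{\rm fr}(\Gamma)$. We must show that $f\in\omega(L)$.

For finite $n$, the set $\pi_0\mathcal L_n$ is finite, so $f$ acts trivially on it. By Proposition 3.2(1), $f$ fixes the canonical class in $\pi_0\mathcal L_\infty$. Therefore $f$ has a lift $\psi\in\Delta_\infty$.

For finite $n$, the image $\Gamma_n$ of $\Delta_n$ has finite index in $\Gamma$. By (4.1), $t$ induces a homomorphism
$$\Gamma_n\longrightarrow\Omega_{d+1}(X_n)/t(J_n).$$
By (G2) it kills $f$. Hence the finite sets
$$\{\lambda\in J_n:\ t(\lambda)=t(\psi)\text{ in }\Omega_{d+1}(X_n)\}$$
are nonempty, and so is their inverse limit.

By Proposition 3.2(1) and (3), this says that $t(\psi)$ lies in the image of $\widehat{J_\infty}\to\widehat{\Omega_{d+1}(M)}$. By (G3), $t(\psi)=t(\lambda)$ for some $\lambda\in J_\infty$. Then $\psi\lambda^{-1}$ is a lift of $f$ on which $t$ vanishes. Lemma 4.1 gives $f\in\omega(L)$. ∎

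## 5. The remaining surgery obstruction

We now prove Theorem B. For odd $d$ it follows from Theorem A, since $L=0$. So let $M$ be closed and smooth, with $d=2k$. Put $Z=Z_M$ and $m=8\,|bP_{d+2}|$. The group $\Gamma$ is finitely generated by Sullivan's theorem.

Below, $\Sigma$ is a closed oriented surface and $\Sigma^\circ$ is the complement of an open disc in it.

### 5.1. Two classical inputs

**Meyer's formula** [Mey]. Let $k$ be odd, and let $V\to\Sigma^\circ$ be a bundle with closed oriented $2k$-dimensional fibre $F$. Suppose its boundary monodromy is homotopic to the identity. Then
$${\rm sgn}(V)=\pm4\langle c,[\Sigma]\rangle. \tag{5.1}$$
Here $c$ is pulled back along the action of $\pi_1\Sigma$ on $H_k(F;\mathbb R)$, and the sign is independent of the bundle.

**Brown's invariant** [Br]. Let $X$ be a space over $BSO$ on which the Wu class $v_{k+2}$ vanishes, and fix a nullhomotopy of this class. Every closed $(2k+2)$-manifold $N$ with $X$-structure has a quadratic refinement
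$$q_N:H^{k+1}(N;\mathbb F_2)\to\mathbb Z/4$$
of its intersection form. Nondegenerate quadratic functions of this kind have an invariant $\beta(q)\in\mathbb Z/8$. We use three properties.

* **(B1)** The value $q_N(u)$ is the image of $[N,u]$ under a homomorphism $\Omega_{2k+2}(X\times K(\mathbb F_2,k+1))\to\mathbb Z/4$. The assignment $N\mapsto\beta(q_N)$ is a homomorphism on $\Omega_{2k+2}(X)$.
* **(B2)** The invariant $\beta$ is additive under orthogonal sums. It vanishes if $q$ vanishes on a subspace of half the dimension.
* **(B3)** Suppose the structure on $N$ factors through a degree-one normal map $N\to E$ to a Poincaré complex over $X$. Then $H^{k+1}(N;\mathbb F_2)$ is the orthogonal sum of $H^{k+1}(E;\mathbb F_2)$ and the surgery kernel. On the kernel, $\beta$ is four times the Arf invariant of the normal map.

### 5.2. Products of commutators in a deep subgroup

Put $K_n=\ker(t:J_n\to\Omega_{d+1}(X_n))$. Choose finite indices $n_0\le n_1\le n_2$ as follows.

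**(a)** The map $H^*(X_{n_0};\mathbb F_2)\to H^*(M;\mathbb F_2)$ is onto, and $v_{k+2}$ vanishes on $X_{n_0}$. This is possible by Proposition 3.2(2), since $v_{k+2}(M)=0$ for degree reasons.

**(b)** The groups $\Omega_{d+2}(X_{n_1})$ and $\Omega_{d+2}(M)$ have the same image in $\Omega_{d+2}(X_{n_0})/m$. This is possible by Proposition 3.2(3) and (G4).

**(c)** The groups $K_{n_2}$ and $K_\infty$ have the same image in $J_{n_1}$. This is possible by (G4), because Proposition 3.2 and (G3) give
$$\lim K_n=\ker\big(\widehat{J_\infty}\to\widehat{\Omega_{d+1}(M)}\big)=\widehat{K_\infty}.$$

Let $\Delta'$ be the kernel of $t:\Delta_{n_2}\to\Omega_{d+1}(X_{n_2})/m$. Its image $\Gamma^*\subset\Gamma$ has finite index.

**Proposition 5.1.** *Suppose $f=\prod_{i=1}^s[a_i,b_i]$ lies in $Z$, with all $a_i,b_i\in\Gamma^*$. Let $V\to\Sigma^\circ$ be the smooth $M$-bundle with these monodromies, so that $\Sigma$ has genus $s$ and $\partial V=T_f$.*

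1. *If $k$ is odd, then $8$ divides ${\rm sgn}(V)$, and $f=\omega({\rm sgn}(V)/8)$.*
2. *If $k$ is even, then $f=1$.*

*Proof.* **Closing up $V$.** Lift $a_i,b_i$ to $\tilde a_i,\tilde b_i\in\Delta'$, and put $\varphi=\prod[\tilde a_i,\tilde b_i]$. Then $t(\varphi)=0$. By Lemma 4.1, $f$ also has a lift $\psi_0\in\Delta_\infty$ with $t(\psi_0)=0$. By (4.1), $\varphi=\psi_0\lambda$ in $\Delta_{n_2}$ for some $\lambda\in K_{n_2}$. By (c), there is therefore a lift $\psi\in\Delta_\infty$ of $f$ such that
$$t(\psi)=0,\qquad \psi=\prod[\tilde a_i,\tilde b_i]\ \text{ in }\Delta_{n_1}. \tag{5.2}$$

Write $\Sigma=\partial\mathcal H$ for a standard handlebody $\mathcal H\subset\mathbb R^3$. Arrange that its meridian discs $D_1,\dots,D_s$ have boundaries in $\Sigma^\circ$, freely homotopic to the loops with monodromies $a_1,\dots,a_s$. Give $\Sigma$ the stable framing induced from $\mathbb R^3$. It induces bounding framings on $\partial\Sigma^\circ$ and on each $\partial D_i$.

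Relation (5.2) gives a map $\Sigma^\circ\to\mathcal M_{n_1}$, and hence an $X_{n_1}$-structure on $V$ whose boundary structure comes from $\psi$. Choose a nullbordism $W$ of $(T_f,\psi)$ with $M$-structure, and form the closed $X_{n_1}$-manifold
$$N=V\cup(-W).$$
By (b), after adding a closed manifold with $M$-structure to $W$, we may assume
$$[N]\in m\,\Omega_{d+2}(X_{n_0}). \tag{5.3}$$
Lemma 4.1 says that $f=\omega(\sigma(W))$. It remains to compute $\sigma(W)$.

**The case of odd $k$.** The intersection form of $M\times D^2$ is zero, so ${\rm sgn}(W)=8\sigma(W)$. Novikov additivity and (5.3) give
$${\rm sgn}(V)-8\sigma(W)={\rm sgn}(N)\equiv0\pmod m.$$
This proves (1).

**The case of even $k$.** Write $X=X_{n_0}$ and use $\mathbb F_2$-coefficients. Glue along the fibre homotopy equivalence $h$ to form
$$E=V\cup_h-(M\times D^2).$$
This Poincaré complex is, up to homotopy, the total space of a fibration over $\Sigma$ with fibre $M$. The $X$-structure on $N$ factors through a degree-one normal map $N\to E$ with Arf invariant $\sigma(W)$. Using the projection to $\Sigma\subset\mathcal H$, we obtain maps
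$$N\longrightarrow E\longrightarrow X\times\mathcal H .$$

Projection to $X$ and transverse preimages of the meridian discs give an isomorphism
$$\Omega_{d+2}(X\times\mathcal H)\cong\Omega_{d+2}(X)\oplus\Omega_{d+1}(X)^s.$$
The components of the class of $N$ are $[N]$ and the elements $\pm t(\tilde a_i)$. All are divisible by $m$, by (5.3) and the definition of $\Delta'$. So the class of $N$ in $\Omega_{d+2}(X\times\mathcal H)$ is divisible by $8$.

Let $I^*\subset H^*(E)$ be the image of $H^*(X\times\mathcal H)$. Divisibility by $8$ has three consequences. By (B1), $\beta(q_N)=0$. Also by (B1), $q_N$ vanishes on $I^{k+1}$. Finally, $[E]$ maps to zero in $H_{d+2}(X\times\mathcal H)$, so the subring $I^*$ is isotropic for the Poincaré pairing.

By (a), the Leray–Hirsch theorem applies to $E\to\Sigma$, using classes pulled back from $X$. The map $H^*(\mathcal H)\to H^*(\Sigma)$ is injective. Hence
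$$\dim H^*(E)=(2+2s)\dim H^*(M),\qquad \dim I^*\ge(1+s)\dim H^*(M).$$
Thus the graded subspace $I^*$ is its own orthogonal complement. In particular, $I^{k+1}$ has half the dimension of $H^{k+1}(E)$.

By (B2), the restriction of $q_N$ to $H^{k+1}(E)$ has zero Brown invariant. By (B3), $0=\beta(q_N)=4\sigma(W)$ in $\mathbb Z/8$. So $\sigma(W)=0$ and $f=1$. ∎

### 5.3. Proof of Theorem B

Theorem A and (G2) give
$${\rm fr}(\Gamma)=\bigcap_{\Gamma'}\big(Z\cap[\Gamma',\Gamma']\big), \tag{5.4}$$
where $\Gamma'$ runs over the finite-index subgroups of $\Gamma^*$. For even $k$, each term is trivial by Proposition 5.1. This proves part (1).

Let $k$ be odd, and put $\bar\Gamma=\Gamma/Z$. Let $\bar\Gamma'\subset\bar\Gamma$ be the image of $\Gamma'$. Every class in $H_2(\bar\Gamma';\mathbb Z)$ is represented by a closed surface, that is, by elements $a_i,b_i\in\Gamma'$ with $\prod[a_i,b_i]\in Z$. Proposition 5.1 and (5.1) therefore give
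$$Z\cap[\Gamma',\Gamma']=\{\zeta^x:8x\in S(\bar\Gamma')\}. \tag{5.5}$$
This proves the required formula with $\bar\Gamma$ in place of ${\rm Mon}(M)$.

It remains to compare the two families of subgroups of $\mathbb Z$. If $\Lambda\subset{\rm Mon}(M)$ has finite index, its preimage $\bar\Gamma'$ satisfies $S(\bar\Gamma')\subset S(\Lambda)$. Conversely, given a finite-index $\bar\Gamma'\subset\bar\Gamma$, we must find a finite-index $\Lambda$ with $S(\Lambda)\subset S(\bar\Gamma')$.

We use Sullivan's theorem in its precise form ([Su2, §13], as stated in [Ha, §6]). There is a homomorphism from $\Gamma$ to the rational points of a linear algebraic $\mathbb Q$-group, with finite kernel and arithmetic image. The action on rational homology factors through an algebraic representation of this group.

Let $\mathbf G$ be its identity component, and let $r$ be the representation on $H_k(M;\mathbb Q)$. The group $\bar\Gamma$ is residually finite by Theorem A and (G1). After shrinking $\bar\Gamma'$, we may therefore identify it with a torsion-free arithmetic subgroup $A\subset\mathbf G(\mathbb Q)$.

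Choose a Levi decomposition $\mathbf G=\mathbf U\rtimes\mathbf R$. Then $r(\mathbf G)=r(\mathbf U)\rtimes r(\mathbf R)$. Let $p:r(\mathbf G)\to r(\mathbf R)$ be the projection. It is a homotopy equivalence on real points, so the class $c$ on $r(\mathbf G)$ is the pullback under $p$ of its restriction to $r(\mathbf R)$.

Since $\mathbf R$ is reductive, it has a connected normal $\mathbb Q$-subgroup $\mathbf R_1$ that maps onto $r(\mathbf R)$ with finite kernel. The torsion-free group $A_1=A\cap\mathbf R_1(\mathbb Q)$ maps isomorphically onto $r(A_1)$. Surjective morphisms of algebraic groups carry arithmetic subgroups to arithmetic subgroups [Bo], so $r(A_1)$ has finite index in $p(r(A))$. Hence
$$\Lambda=r(A)\cap p^{-1}(r(A_1))$$
has finite index in ${\rm Mon}(M)$, and
$$S(\Lambda)\subset S(r(A_1))=S(A_1)\subset S(A).$$
This proves part (2). ∎

**Examples.** If $\dim H_k(M;\mathbb R)\le2$, then ${\rm Mon}(M)$ is virtually free, so ${\rm fr}(\Gamma)=1$. If $M$ has a connected summand $W_2^{2k}$, then Deligne's theorem, recalled below, gives $8\in S(\Lambda)$ for every finite-index $\Lambda$. So ${\rm fr}(\Gamma)=Z_M$. These two cases recover the computation in [KKM].

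## 6. Finite fundamental groups

The proof of Theorem C has two steps. We first show that certain extensions of symplectic groups have infinite finite residual when $c$ vanishes rationally on them. We then use multiplicativity of the signature in finite covers to produce such an extension.

### 6.1. An algebraic criterion

Fix $g\ge4$. For finite-index subgroups $\Lambda\subset{\rm Sp}_{2g}(\mathbb Z)$ we use three results.

* **Superrigidity** (Bass–Milnor–Serre; see [KuRW, Theorem 2.2]). Every finite-dimensional rational representation of $\Lambda$ agrees on a finite-index subgroup with an algebraic representation of ${\rm Sp}_{2g}$.
* **Borel's theorem** (in the range of [KuRW, Theorem 2.3]). If $V$ is algebraic, then $H^1(\Lambda;V)=0$, and multiplication by $c$ is an isomorphism $V^\Lambda\to H^2(\Lambda;V)$.
* **Deligne's theorem** [De], which holds for all $g\geq 2$. The central extension of $\Lambda$ by $\mathbb Z$ classified by $c$ has finite residual $2\mathbb Z$.

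We also need an elementary fact.

**(E)** Let $Q$ be finitely generated, and let $A\cong\mathbb Z^j$ be a $Q$-module. An extension of $Q$ by $A$ whose class vanishes in $H^2(Q;A\otimes\mathbb Q)$ splits over a finite-index subgroup of $Q$.

Indeed, the extension embeds in $(A\otimes\mathbb Q)\rtimes Q$. Being finitely generated, it lies in some $\frac1lA\rtimes Q$, where it has finite index. Its intersection with $Q$ gives the splitting.

**Proposition 6.1.** *Let $\phi:G\to{\rm Sp}_{2g}(\mathbb Z)$ have finite-index image and virtually polycyclic kernel. If $\phi^*c=0$ in $H^2(G;\mathbb Q)$, then ${\rm fr}(G)$ is infinite.*

*Proof.* Consider groups $Q$ with a homomorphism $\phi$ onto a finite-index subgroup of ${\rm Sp}_{2g}(\mathbb Z)$. Say that $Q$ has *type 0* if $\ker\phi$ is finite. Say that it has *type 1* if there is a finite normal subgroup $F\subset\ker\phi$ such that $Q/F$ is a central extension of $\phi(Q)$ by $\mathbb Z$ with rationally nonzero class $e$. Both types pass to finite-index subgroups.

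In type 1, Borel's theorem gives $ae=bc$ in integral cohomology for some nonzero integers $a,b$. So $Q/F$ and Deligne's extension of $\phi(Q)$ both embed with finite index in the extension classified by $ae$. Thus in both types, ${\rm fr}(Q)$ has finite index in $\ker\phi$.

We claim that, even without the assumption on $\phi^*c$, the group $G$ has a subgroup of type 0 or type 1. This proves the proposition: the class $c$ is rationally nonzero on a group of type 0, and a group of type 1 has infinite finite residual.

We prove the claim by induction on the Hirsch length of $\ker\phi$. If the kernel is finite, there is nothing to prove. Otherwise it has a nontrivial characteristic free abelian subgroup $A$. By induction, $G/A$ has a subgroup $Q$ of type 0 or 1. Let
$$1\to A\to E\to Q\to1$$
be its preimage, and put $V=A\otimes\mathbb Q$.

The action of $Q$ on $A$ kills ${\rm fr}(Q)$, because ${\rm GL}(A)$ is residually finite. After replacing $Q$ by a finite-index subgroup, the action therefore factors through $\Lambda=\phi(Q)$. By superrigidity we may also assume it is algebraic.

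If $Q$ has type 1, then $H^2(Q;V)=H^2(Q/F;V)$. Borel's theorem and the Gysin sequence
$$V^\Lambda\xrightarrow{\ e\ }H^2(\Lambda;V)\to H^2(Q/F;V)\to H^1(\Lambda;V)$$
show that this group is zero. By (E), a finite-index subgroup of $Q$ lifts to $G$, and the lift has type 1.

If $Q$ has type 0, the rational class of $E$ is $v\cdot c$ for some $v\in V^\Lambda$. If $v=0$, then (E) gives a subgroup of type 0.

If $v\ne0$, put $A_0=A\cap\mathbb Qv\cong\mathbb Z$. This is central in $E$. Apply (E) to $E/A_0$. We obtain a subgroup $E'\subset E$ that is a central extension of a finite-index subgroup of $Q$ by $A_0$, with rationally nonzero class. The kernel of $\phi|_{E'}$ contains $A_0$ as a central subgroup of finite index. Its torsion elements therefore form a finite normal subgroup with infinite cyclic quotient. So $E'$ has type 1. ∎

### 6.2. Proof of Theorem C

Let $\pi=\pi_1M$, and let $\widetilde M$ be the universal cover. Let $\Gamma$ be any of the six groups in the theorem. Let $\Gamma^\pi$ be the corresponding group of $\pi$-equivariant automorphisms of $\widetilde M$, modulo equivariant isotopy or pseudoisotopy.

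Isotopies and pseudoisotopies lift to $\widetilde M$. So the kernel of $\Gamma^\pi\to\Gamma$ consists of classes of deck transformations, and is finite. By (G1), it suffices to find a subgroup $G\subset\Gamma^\pi$ satisfying the hypotheses of Proposition 6.1.

**Step 1: construction of $G$.** Write $W_{j,1}$ for $W_j^{2k}$ minus an open disc. Choose $g$ disjoint copies of $W_{1,1}$ in $M$, away from a basepoint. Let $e_i,f_i\in H_k(M)$ be their standard homology classes, and let $U$ be the span of these classes. Choose a lift of each copy to $\widetilde M$.

Take $i\ne j$, $u\in\{e_i,f_i\}$ and $v\in\{e_j,f_j\}$. The transformation
$$\tau_{u,v}(z)=z+\langle z,u\rangle v+\langle z,v\rangle u$$
preserves the intersection form of $W_{2,1}$ and its standard quadratic refinement. It is therefore induced by a diffeomorphism of $W_{2,1}$ that is the identity near the boundary [Kr1].

For each $\gamma\in\pi$, embed $W_{2,1}$ in $M$ by joining the $i$-th and $j$-th copies along a thickened arc. Choose the arc so that its lift joins the chosen $i$-th lift to the $\gamma$-translate of the chosen $j$-th lift. Implant the diffeomorphism above, and take its lift to $\widetilde M$ that is the identity over the basepoint. This lift is equivariant, and it acts on $H_k(\widetilde M)$ by
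$$z\longmapsto z+\sum_{x\in\pi}\big(\langle z,x\tilde u\rangle\,x\gamma\tilde v+\langle z,x\gamma\tilde v\rangle\,x\tilde u\big).$$
It acts trivially in all other degrees, since it is supported in copies of $W_{2,1}$.

Let $\theta_{u,v}$ be the composite of these diffeomorphisms over all $\gamma\in\pi$. Write $\bar u=\sum_xx\tilde u$ for the transfer of $u$. The translates of $\tilde u$ and $\tilde v$ are mutually orthogonal. So $\theta_{u,v}$ acts on $H_k(M)$ by $\tau_{u,v}^{|\pi|}$, and on $H_k(\widetilde M)$ by
$$z\longmapsto z+\langle z,\bar u\rangle\bar v+\langle z,\bar v\rangle\bar u. \tag{6.1}$$

Let $G_0\subset\pi_0{\rm Diff}(M,*)$ be generated by all the $\theta_{u,v}$, and let $G$ be its image in $\Gamma^\pi$. The action on $U$ defines $\phi:G\to{\rm Sp}_{2g}(\mathbb Z)$.

The image of $\phi$ contains a nontrivial element of each short root subgroup. Taking commutators, it also contains one of each long root subgroup. Such a subgroup of ${\rm Sp}_{2g}(\mathbb Z)$ has finite index, by a theorem of Tits [Ti].

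The transfer is $G$-equivariant and multiplies intersection numbers by $|\pi|$. By (6.1), $G$ acts trivially on the orthogonal complement of the transfer of $U$. Consequently:

> **(R)** As real symplectic representations of $G$, both $H_k(M;\mathbb R)$ and $H_k(\widetilde M;\mathbb R)$ are orthogonal sums of $\phi$ and a trivial representation.

**Step 2: the kernel of $\phi$ is virtually polycyclic.** It suffices to treat the kernel $T$ of $G_0\to{\rm Sp}_{2g}(\mathbb Z)$.

The group $T$ acts trivially on $\pi$ and on $H_*(\widetilde M;\mathbb Q)$. It therefore acts unipotently on each $\pi_i(M)\otimes\mathbb Q$ for $i\ge2$. To see this, note that an automorphism of a minimal Quillen model that is the identity on indecomposables is unipotent in each degree. The groups $\pi_iM$ are finitely generated, so the image of $T$ in $\prod_{i\le d}{\rm Aut}(\pi_iM)$ is virtually polycyclic.

The pointed homotopy classes of self-equivalences of $M$ that act trivially on $\pi_iM$ for $i\le d$ form a polycyclic group. Indeed, the Postnikov tower filters this group with quotients that are subquotients of the finitely generated groups $H^i(\tau_{\le i-1}M;\pi_iM)$, for $2\le i\le d$.

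Finally, the kernel of $\pi_0{\rm Diff}(M)\to\pi_0{\rm hAut}(M)$ is virtually polycyclic when $\pi$ is finite and $d\ge6$ (see [BKK, §2]). This follows from the surgery exact sequence, finite generation of the Wall groups of finite groups, and finite generation of the abelian group of components of the pseudoisotopy space. Adding a basepoint changes the mapping class group only by a finite kernel. Combining these facts, $T$ is virtually polycyclic.

**Step 3: $\phi^*c$ vanishes rationally.** Represent a class $\alpha\in H_2(G;\mathbb Z)$ by a relation $\prod[a_i,b_i]=1$ in $G$. Choose equivariant diffeomorphisms representing the $a_i$ and $b_i$. They give an $M$-bundle $V\to\Sigma^\circ$ and a $\pi$-cover $\widetilde V\to V$ that is an $\widetilde M$-bundle over $\Sigma^\circ$.

The boundary monodromy is equivariantly pseudoisotopic to the identity, at least topologically. So $\partial V$ is homeomorphic to $M\times S^1$, compatibly with the covers. Attach $M\times D^2$ and $\widetilde M\times D^2$. This gives a closed oriented topological manifold $E$ and a $|\pi|$-sheeted cover $\widetilde E$.

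Novikov additivity, (5.1) and (R) give
$${\rm sgn}(\widetilde E)={\rm sgn}(E)=\pm4\langle\phi^*c,\alpha\rangle .$$
On the other hand, the signature is multiplicative in finite covers of closed oriented topological manifolds [Sc]. So
$${\rm sgn}(\widetilde E)=|\pi|\,{\rm sgn}(E).$$
Since $|\pi|>1$, we conclude that $\langle\phi^*c,\alpha\rangle=0$ for every $\alpha$. Hence $\phi^*c=0$ in $H^2(G;\mathbb Q)$.

Proposition 6.1 now shows that ${\rm fr}(G)$ is infinite. Therefore ${\rm fr}(\Gamma)$ is infinite. ∎

## References

[BK] A. K. Bousfield, D. M. Kan, *Homotopy limits, completions and localizations*, Lecture Notes in Math. 304 (1972).

[BKK] M. Bustamante, M. Krannich, A. Kupers, *Finiteness properties of automorphism spaces of manifolds with finite fundamental group*, arXiv:2103.13468.

[BLR] D. Burghelea, R. Lashof, M. Rothenberg, *Groups of automorphisms of manifolds*, with an appendix by E. Pedersen, Lecture Notes in Math. 473 (1975).

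[Bo] A. Borel, *Density and maximality of arithmetic subgroups*, J. Reine Angew. Math. 224 (1966).

[Br] E. H. Brown, *Generalizations of the Kervaire invariant*, Ann. of Math. 95 (1972).

[Ce] J. Cerf, *La stratification naturelle des espaces de fonctions différentiables réelles et le théorème de la pseudo-isotopie*, Publ. Math. IHÉS 39 (1970).

[De] P. Deligne, *Extensions centrales non résiduellement finies de groupes arithmétiques*, C. R. Acad. Sci. Paris 287 (1978).

[Ha] R. Hain, *Mapping class groups of simply connected Kähler manifolds*, arXiv:2304.01410.

[KKM] M. Krannich, A. Kupers, F. Mezher, *Framed configuration spaces and exotic spheres*, arXiv:2509.19074.

[Kr1] M. Kreck, *Isotopy classes of diffeomorphisms of $(k-1)$-connected almost-parallelizable $2k$-manifolds*, in Lecture Notes in Math. 763 (1979).

[Kr2] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999).

[KRW] M. Krannich, O. Randal-Williams, *Mapping class groups of simply connected high-dimensional manifolds need not be arithmetic*, arXiv:2105.11158.

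[KS] R. Kirby, L. Siebenmann, *Foundational essays on topological manifolds, smoothings, and triangulations*, Ann. of Math. Studies 88 (1977).

[Ku] A. Kupers, *Mapping class groups of manifolds with boundary are of finite type*, arXiv:2204.01945.

[KuRW] A. Kupers, O. Randal-Williams, *On the cohomology of Torelli groups*, arXiv:1901.01862.

[Mey] W. Meyer, *Die Signatur von lokalen Koeffizientensystemen und Faserbündeln*, Bonner Math. Schriften 53 (1972).

[Mez] F. Mezher, *Residual finiteness of some automorphism groups of high dimensional manifolds*, arXiv:2410.08902.

[Ro] C. Rourke, *Embedded handle theory, concordance and isotopy*, in *Topology of Manifolds*, Markham (1970).

[RS] D. Reutter, C. Schommer-Pries, *Semisimple field theories detect stable diffeomorphism*, arXiv:2206.10031.

[Sc] J. A. Schafer, *Topological Pontrjagin classes*, Comment. Math. Helv. 45 (1970).

[Se] D. Segal, *Polycyclic groups*, Cambridge University Press (1983).

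[Su1] D. Sullivan, *Genetics of homotopy theory and the Adams conjecture*, Ann. of Math. 100 (1974).

[Su2] D. Sullivan, *Infinitesimal computations in topology*, Publ. Math. IHÉS 47 (1977).

[Ti] J. Tits, *Systèmes générateurs de groupes de congruence*, C. R. Acad. Sci. Paris 283 (1976).

[Tr] G. Triantafillou, *Diffeomorphisms of manifolds with finite fundamental group*, Bull. Amer. Math. Soc. 31 (1994), arXiv:math/9407221.

[Wa] C. T. C. Wall, *Surgery on compact manifolds*, second edition, Amer. Math. Soc. (1999).
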